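\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\bk}{{\mathbf{k}}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bP}{{\mathbf{P}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\PSL}{{\operatorname{PSL}}}
\newcommand{\Sp}{{\operatorname{Sp}}}
\newcommand{\tw}[1]{{}^{#1}\!}
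\newcommand{\dq}{/\!\!/}
\let\eps=\epsilon
\let\ga=\gamma
\let\la=\lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{conjA}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Brauer's $k(B)$-conjecture for the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Brauer's $k(B)$-conjecture for $p=2$: the number of irreducible
characters in any $2$-block of any finite group is at most the order of its
defect groups. The main new tool is that every finite group $G$ has a subgroup
$H$ of odd order with $k(G)\le|G|_2\,k(H)$, and that this remains true above
characters of a normal subgroup. It allows us to reduce the conjecture to a
condition on blocks of quasi-simple groups, which we then verify.
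\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

This paper answers, for the prime~2, Brauer's question on the number of
irreducible characters in a block.

Let $B$ be a $p$-block of a finite group $G$, and let $D$ be a defect group
of~$B$. We denote by $k(B)$ the number of ordinary irreducible characters in
$B$, and by $k(G)$ the number of conjugacy classes of $G$. The following is
Problem~20 in Brauer's list \cite{Br63}:

\begin{conjA}[Brauer]
 For every $p$-block $B$ with defect group $D$ we have $k(B)\le|D|$.
\end{conjA}

The general bound of Brauer and Feit \cite{BF59} is $k(B)\le\frac14|D|^2+1$.
For $p$-solvable groups Nagao \cite{Nag62} reduced the conjecture to the
$k(GV)$-problem, whose solution was completed in \cite{GMRS}. The conjecture is
also known for many special defect groups, see Sambale \cite{Sa14}. For
2-blocks with abelian defect groups it follows from the work of Kessar--Malle
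\cite{KM13} and Ruhstorfer \cite{Ru22} on height zero characters, together with
\cite{GMRS}.

Malle \cite{MkB} showed that for $p\ge5$ blocks of quasi-simple groups are not
minimal counterexamples. In \cite{Ma18} he proved the same for two inequalities
of Malle and Navarro \cite{MN06}, the first of which, combined with the
Alperin--McKay conjecture, would imply Brauer's conjecture. These papers leave
two obstacles. They provide no reduction from arbitrary groups to quasi-simple
ones, and their methods do not cover the 2-blocks of groups of Lie type in odd
characteristic. We overcome both for Brauer's conjecture at the prime~2:

\begin{thmA}
 Let $B$ be a $2$-block of a finite group, with defect group $D$. Then
 $k(B)\le|D|$.
\end{thmA}

Theorem~1 contains the inequality $k(V\rtimes H)\le|V|\,|H|_2$ for every
faithful $\FF_2H$-module~$V$. So any proof has to deal with a form of the
non-coprime $k(GV)$-problem studied in \cite{GT05,GM13}. We do this without
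analysing modules, by means of the following purely group theoretic result.
For $N\unlhd H$ and $X\subseteq\Irr(N)$, let $k(H|X)$ be the number of
irreducible characters of $H$ lying above a member of $X$.

\begin{thmB}
 Let $N$ be a normal subgroup of a finite group $G$ and let $X\subseteq\Irr(N)$
 be $G$-stable. Then there is a subgroup $N\le H\le G$ with $|H:N|$ odd and
 $$k(G|X)\le|G:N|_2\;k(H|X).$$
\end{thmB}

When $G/N$ is solvable one can take for $H/N$ a Hall subgroup. Thus Theorem~2
supplies a substitute for Hall $2'$-subgroups in arbitrary groups. The closest
earlier result we know is that of Liebeck and Pyber \cite{LP97}, which bounds
$k(G)$ by the order of a solvable subgroup.

Our proofs depend on the classification of finite simple groups and on the
$k(GV)$-theorem. The counting arguments build on those of Nagao and of Gallagher
\cite{Ga70}. The reduction to isolated blocks rests on the theorem of
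Bonnaf\'e, Dat and Rouquier \cite{BDR17}, whose equivariant use goes back to
Ruhstorfer \cite{RuJ}. For the isolated blocks of exceptional groups we rely on
\cite{En00,KM13,Ru22}. We make no claim for odd primes. There, $|S|_p$ can be
much smaller than the number of classes of maximal tori of a simple group $S$
of Lie type, and our proof of Theorem~2 does not carry over.
\medskip

In Section~\ref{sec:red} we reduce Theorem~2 to a property of simple groups,
and in Section~\ref{sec:qs} we reduce Theorem~1 to a property of blocks of
quasi-simple groups (Theorem~\ref{thm:red}). Both properties are checked for
alternating and sporadic groups in Section~\ref{sec:alt}, and for groups of Lie
type in characteristic~2 in Section~\ref{sec:def}. Section~\ref{sec:cross}
treats odd characteristic, except for the non-principal isolated blocks of
exceptional groups. These are the subject of Section~\ref{sec:exc}, where the
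proofs are completed.

\section{First reductions} \label{sec:red}

All blocks are 2-blocks. We identify a block with its algebra over a large
enough complete discrete valuation ring $\cO$ of characteristic~0 with
algebraically closed residue field $\bk$ of characteristic~2. We use freely that
groups of odd order are solvable, and that a permutation group of odd order and
degree $n$ has order less than $3^{n/2}$, see \cite{Di67}.

\subsection{Counting characters}

For a finite group $Y$ acting on a finite set $X$ put
$$k(X\dq Y):=\sum_{x\in X/Y}k(Y_x)
  =\frac1{|Y|}\sum_{\substack{g,h\in Y\\ gh=hg}}|X^{\langle g,h\rangle}|.$$

\begin{lem}   \label{lem:orb}
 \begin{enumerate}
  \item[\rm(a)] If $X,X'$ are $Y$-sets with $|X^U|\le m\,|X'^U|$ for all
   $U\le Y$, then $k(X\dq Y)\le m\,k(X'\dq Y)$.
  \item[\rm(b)] Let $Y_i$ act on $X_i$ for $i=1,2$, and let $Y\le Y_1\times Y_2$
   have image $\bar Y$ in $Y_2$. Then
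   $k(X_1\times X_2\dq Y)\le k(X_1\dq(Y\cap Y_1))\,k(X_2\dq\bar Y)$.
  \item[\rm(c)] If $|Y|$ is odd and $V$ is a faithful $\FF_2Y$-module, then
   $k(V\dq Y)\le|V|$.
 \end{enumerate}
\end{lem}

\begin{proof}
Part~(a) is clear. For~(b) let $c(U)=|U|\,k(U)$ be the number of commuting pairs
in a group $U$, so that $k(X\dq Y)=|Y|^{-1}\sum_{x\in X}c(Y_x)$. Now $c$ is
monotone under inclusion, and $c(U)\le c(U_0)\,c(U/U_0)$ for $U_0\unlhd U$ by
\cite{Ga70}. Hence $c(Y_{(x_1,x_2)})\le c((Y\cap Y_1)_{x_1})\,c(\bar Y_{x_2})$,
and we sum over $(x_1,x_2)$. In~(c) we have $k(V\dq Y)=k(V^*\rtimes Y)$, so this
is the $k(GV)$-theorem \cite{GMRS}.
\end{proof}

Now let $G,N,X$ be as in Theorem~2 and $\bar G:=G/N$. For $H\le\bar G$ with
preimage $\hat H$ in $G$ write $f(H):=k(\hat H|X)$. The first two parts of the
next lemma are classical, see \cite{Ga70}. The third is the basis of our method.

\begin{lem}   \label{lem:count}
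 \begin{enumerate}
  \item[\rm(a)] $f(H)\le k(X\dq H)\le|X|\,k(H)$.
  \item[\rm(b)] $f(\bar G)\le|\bar G:H|\,f(H)$.
  \item[\rm(c)] Let $t_1,\ldots,t_m\in\bar G$ be $2$-elements and let
   $H_i\le C_{\bar G}(t_i)$ be subgroups of odd order, such that every conjugacy
   class of $\bar G$ meets some coset $t_iH_i$. Then
   $f(\bar G)\le\sum_i f(H_i)$.
 \end{enumerate}
\end{lem}

\begin{proof}
For $\theta\in X$ let $\alpha$ be the associated factor set of $\bar G_\theta$.
For commuting $x,c\in\bar G_\theta$ put
$\langle x,c\rangle_\theta=\alpha(x,c)/\alpha(c,x)$, which is multiplicative in
each argument. Call $\theta$ \emph{special for $(H,x)$} if $x\in H_\theta$ and
$\langle x,c\rangle_\theta=1$ for all $c\in C_{H_\theta}(x)$. By \cite{Ga70},
$k(\hat H|\theta)$ is the number of classes of $H_\theta$ for whose elements
$\theta$ is special. This gives~(a), and also
$$f(H)=\sum_x\kappa_H(x),$$
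where $x$ runs over representatives of the classes of $H$, and $\kappa_H(x)$ is
the number of $C_H(x)$-orbits on the characters that are special for $(H,x)$.

For~(b), a character $\chi$ of $G$ above $\psi\in\Irr(\hat H)$ has
$\chi(1)\ge\psi(1)$. So at most $|\bar G:H|$ irreducible characters lie above any
given $\psi$.

For~(c), choose in each class of $\bar G$ an element $x=t_iy$ with $y\in H_i$.
Then $y$ is a power of $x$, and $C_{H_i}(y)\le C_{\bar G}(x)$. So any character
special for $(\bar G,x)$ is special for $(H_i,y)$, and
$\kappa_{\bar G}(x)\le\kappa_{H_i}(y)$. For fixed $i$, distinct classes of
$\bar G$ give elements $y$ that are not conjugate in $H_i$. Summing over all
classes proves~(c).
\end{proof}

\subsection{Covers}

Let $S$ be non-abelian simple and $S\le A\le\Aut(S)$ with $|A:S|$ odd. A
\emph{cover of $A$ of size $m$} is a list of pairs $(t_i,H_i)$, $1\le i\le m$,
with $t_i\in S$ a 2-element and $H_i\le C_A(t_i)$ of odd order, such that
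$SH_i=A$ for all $i$ and every class of $A$ meets some $t_iH_i$. Since $A=H_iS$,
every element of $A$ is then even $S$-conjugate into some $t_iH_i$. So by
intersection we obtain a cover of the same size for each group between $S$
and~$A$.

\begin{defn}
 We call $S$ \emph{coverable} if for every $S\le A\le\Aut(S)$ with $|A:S|$ odd
 one of the following holds:
 \begin{enumerate}
  \item[(S1)] $\sqrt3\,|A:S|\,k(S)\le|S|_2$; or
  \item[(S2)] some $S\le A_0\le A$ has a cover of size at most $|S|_2/|A:A_0|$.
 \end{enumerate}
\end{defn}

\begin{prop}   \label{prop:thm2}
 If all non-abelian simple groups are coverable, then Theorem~{\rm2} holds.
\end{prop}

\begin{proof}
We use induction on $|\bar G|$. Let $1\ne M\unlhd\bar G$. Induction, applied to
the preimage of $M$ and its characters above $X$, gives $M\le G_1\le\bar G$ with
$|G_1:M|$ odd and $f(\bar G)\le|\bar G:M|_2\,f(G_1)$. If $G_1<\bar G$ we finish
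by applying induction to $G_1$. So we may assume that every proper quotient of
$\bar G$ has odd order. If $\bar G$ is solvable, apply Lemma~\ref{lem:count}(b)
to a Hall $2'$-subgroup. Otherwise $\bar G$ has a unique minimal normal subgroup
$S^n$, with $S$ non-abelian simple, and
$$S^n\le\bar G\le A\wr T$$
for some $S\le A\le\Aut(S)$ and $T\le\fS_n$ with $|A:S|$ and $|T|$ odd.

In case (S1) we have $k(\bar G)\le k(S)^n|A:S|^n|T|\le|\bar G|_2$. So $H=N$ is
as required, by Lemma~\ref{lem:count}(a).

In case (S2) let $(t_i,H_i)_{i\in I}$ be the cover of $A_0$. For
$\omega\in I^n$, with stabiliser $T_\omega$ in $T$, put
$$t_\omega=(t_{\omega_1},\ldots,t_{\omega_n}),\qquad
  H_\omega=(H_{\omega_1}\times\cdots\times H_{\omega_n})\rtimes T_\omega.$$
Then $H_\omega$ has odd order and centralises $t_\omega$. Let $x\in A_0\wr T$
have image $\sigma\in T$. The $A_0^n$-class of $x$ is determined by $\sigma$ and
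the classes of the cycle products of $x$. A cycle of $\sigma$ has odd length
$c$. The pairs $(t_i^c,H_i)$ again form a cover, because raising the 2-part of
each element to the $c$th power permutes the classes of $A_0$. So the cycle
product is conjugate into $t_i^cH_i$ for some $i$. Let $\omega$ take the value
$i$ on this cycle. Then $x$ is $A_0^n$-conjugate into $t_\omega H_\omega$. As
$SH_i=A_0$ for all $i$, it is even $S^n$-conjugate into that coset.

Thus Lemma~\ref{lem:count}(c) applies to $G_0:=\bar G\cap(A_0\wr T)$ and the
pairs $(t_\omega,H_\omega\cap G_0)$. With Lemma~\ref{lem:count}(b) we get
$$f(\bar G)\le|A:A_0|^n\,|I|^n\max_\omega f(H_\omega\cap G_0)
  \le|\bar G|_2\max_\omega f(H_\omega\cap G_0).\qedhere$$
\end{proof}

\section{Reduction to quasi-simple groups} \label{sec:qs}

Let $b$ be a $G$-stable block of $N\unlhd G$. Following Dade \cite{Da73}, let
$G[b]\unlhd G$ be the group of elements acting as inner automorphisms on the
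algebra $b$. It contains $N$ and fixes every character in $b$.

\begin{lem}   \label{lem:Dade}
 Let $P$ be a defect group of $b$.
 \begin{enumerate}
  \item[\rm(a)] Each block of $G[b]$ covering $b$ is covered by a unique block
   of $G$.
  \item[\rm(b)] If $G=G[b]$ and $|G:N|$ is odd, then each block of $G$ covering
   $b$ is the tensor product of $b$ with a matrix algebra. In particular it has
   exactly one irreducible character above each $\theta\in\Irr(b)$.
  \item[\rm(c)] If $|G:N|$ is odd, then $|G:G[b]|\le|\Aut(P)|_{2'}$.
 \end{enumerate}
\end{lem}

\begin{proof}
For~(a) see \cite{Da73} or \cite[Thm.~3.5]{Mu13}, and for~(b) see \cite{Ku90}.
For~(c) let $(P,e)$ be a maximal $b$-Brauer pair, and let $C$ be the stabiliser
of $e$ in $C_G(P)$. The group $E_G=N_G(P,e)/PC$ is a subgroup of odd order of
$\Out(P)$. It contains the inertial quotient $E$ of $b$, and $|G:NC|=|E_G:E|$.
By \cite[Cor.~12.6]{Da73} (see \cite[Thm.~3.13]{Mu13}) there is a homomorphism
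$\omega:C\to\Hom(E,\bk^\times)$ with $G[b]=N\ker\omega$. Hence
$|G:G[b]|\le|E_G|$.
\end{proof}

\begin{defn}
 Let $K$ be quasi-simple with centre of odd order, and $b$ a block of $K$ with
 defect group $P\ne1$. We call $b$ \emph{good} if for every subgroup of odd
 order of $\Aut(K)$ stabilising $b$, its image $O$ in the outer automorphism
 group $\Out(b)$ of the algebra $b$ satisfies one of the following:
 \begin{enumerate}
  \item[(G1)] $\sqrt3\,|O|\,k(b)\le|P|$; or
  \item[(G2)] there is a faithful $\FF_2O$-module $V$ with $1<|V|\le|P|$ such
   that $|\Irr(b)^U|\le|P|/|V:V^U|$ for all $U\le O$.
 \end{enumerate}
\end{defn}

If $O=1$ and $k(b)\le|P|$, then (G2) holds with $V=\FF_2$. Applying
Lemma~\ref{lem:Dade}(c) to a semidirect product shows that always
$|O|\le|\Aut(P)|_{2'}$.

Let $\bG$ be a simple algebraic group of simply connected type in odd
characteristic, with Steinberg map $F$. Each block of a central quotient of
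$\bG^F$ lies in a series $\cE_2(\bG^F,s)$, with $s\in\bG^{*F}$ semisimple of odd
order \cite[Thm.~9.12]{CE}. The block is \emph{isolated} if
$C_{\bG^*}^\circ(s)$ lies in no proper Levi subgroup of $\bG^*$.

\begin{thm}   \label{thm:red}
 Suppose that Theorem~{\rm2} holds but Theorem~{\rm1} fails. Then some
 quasi-simple group $K$ with centre of odd order has a block of positive defect
 which is not good. If $K$ is a quotient of a group $\bG^F$ as above, this block
 is isolated.
\end{thm}

\begin{proof}
Let $(G,B)$ be a counterexample to Theorem~1 with $|G:Z|$ minimal, where
$Z=O_{2'}(Z(G))$, and let $D$ be a defect group of $B$. Morita equivalences over
$\cO$ preserve $k(B)$ and $|D|$. So by the Fong--Reynolds reductions (see
\cite[\S6.8]{Li}), $B$ covers a unique block of each normal subgroup, and this
block has defect zero only if the subgroup lies in $Z$. Recall that if $B$ is the
only block covering a $G$-stable block of $M\unlhd G$, then
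$|D|=|D\cap M|\,|G:M|_2$.
\smallskip

\emph{Step 1: $O_2(G)=1$.}
Otherwise let $V$ be a minimal normal 2-subgroup, $C=C_G(V)$, and $c$ the block
of $C$ covered by $B$. Then $B$ is the only block covering $c$. Let $\bar c$ be
the block of $C/V$ dominated by $c$. For $\la\in\Irr(V)$ the $\cO$-free algebra
$c\otimes_{\cO V,\la}\cO$ reduces to $\bk\otimes\bar c$, so the rank of its
centre is at most $k(\bar c)$. Thus at most $k(\bar c)$ characters of $c$ lie
above $\la$ (compare \cite[Thm.~C]{Na17}). By minimality
$k(\bar c)\le|D\cap C:V|$. Theorem~2 and Lemmas~\ref{lem:orb}
and~\ref{lem:count}(a) now give a subgroup $H\le G/C$ of odd order with
$$k(B)\le|G:C|_2\,k(\Irr(c)\dq H)\le|G:C|_2\,|D\cap C:V|\,k(\Irr(V)\dq H)
  \le|D|,$$
a contradiction.

So $N:=F^*(G)=ZK_1\cdots K_n$, with quasi-simple $K_i$ whose centres have odd
order. Clearly $n\ge1$. The block of $N$ covered by $B$ is
$b\cong b_1\otimes\cdots\otimes b_n$, where $b_i$ is a block of $K_i$ with defect
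group $P_i\ne1$.
\smallskip

\emph{Step 2: $|G:N|$ is odd.}
Let $B_1$ be the block of $G[b]$ covered by $B$. By Theorem~2 there is
$G[b]\le H\le G$ with $|H:G[b]|$ odd and $k(B)\le|G:G[b]|_2\,k(H|\Irr(B_1))$. By
Lemma~\ref{lem:Dade}(a) the characters of $H$ above $B_1$ form a single block,
whose defect groups have order $|D\cap G[b]|=|D|/|G:G[b]|_2$. So $H=G$ by
minimality.

Since $G[b]$ fixes all characters of $b$ and $k(b_i)\ge2$, it normalises each
$K_i$. Thus $G[b]/N$ embeds in $\prod\Out(K_i)$, and $G/N$ is solvable. Going up
a chief series from $N$ to $G$, we see that $DN/N$ is a Sylow 2-subgroup of
$G/N$. Let $R/N=O_{2'}(G/N)$, and let $c$ be the block of $R$ covered by $B$.
The solvable group $G/R$ has only one block, so $k(G/R)\le|G:R|_2$ by
\cite{Nag62,GMRS}. Hence $k(B)\le|G:R|_2\,k(c)$ by Lemma~\ref{lem:count}(a), and
minimality forces $R=G$.
\smallskip

\emph{Step 3: If $K_i$ is a quotient of $\bG^F$, then $b_i$ is isolated.}
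Suppose that $b_1$, say, lies in $\cE_2(\bG^F,s)$ and is not isolated. Let
$\bL<\bG$ be dual to the smallest Levi subgroup containing
$C_{\bG^*}^\circ(s)$, and let $e$ be the idempotent of $\cE_2(\bL^F,s)$. Let
$L_1\le M_1$ be the images in $K_1$ of $\bL^F$ and $N_{\bG^F}(\bL,e)$. Then
$M_1/L_1$ is a section of the component group of $C_{\bG^*}(s)$, so it is cyclic
of odd order. In particular $M_1<K_1$.

By \cite[Thms.~1.1 and~1.3]{BDR17}, a summand of the cohomology of a
Deligne--Lusztig variety for $\bL$ extends to a bimodule $\cM_1$ inducing a
Morita equivalence between $b_1$ and a block $c_1$ of $M_1$. (The equivalence
passes to central quotients since $Z(\bG^F)$ acts in the same way on both sides.)
Moreover, as a $(K_1,L_1)$-bimodule $\cM_1$ is independent of the parabolic
subgroup used. So it is stable under all automorphisms fixing $b_1$ and
$(\bL,e)$.

We claim that $\cM_1$ is indecomposable as a $(K_1,L_1)$-bimodule, that is, the
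centraliser of $L_1$ in $c_1$ is local. This is clear if $M_1=L_1$. Otherwise
$\bG$ has type $A$ or $E_6$, so $\bL$ has only classical factors. Then $s$ is
central in $\bL^*$, and by \cite[Thm.~21.14]{CE} $e$ is the twist of the
principal block by a linear character. This character extends to $M_1$. After
twisting we may therefore assume that $c_1$ is the principal block, covering the
principal block $b_0$ of $L_1$. In the centraliser of $L_1$, the homogeneous
components outside $M_1[b_0]$ lie in the radical. The remaining ones form the
centraliser of $L_1$ in the principal block of $M_1[b_0]$, which is $Z(b_0)$ by
Lemma~\ref{lem:Dade}(b). This proves the claim.

Transport these data to the $G$-conjugates of $K_1$. For the other components
put $L_i=M_i=K_i$ and $\cM_i=b_i$. Let $L=ZL_1\cdots L_n$, $M=ZM_1\cdots M_n$
and $\cM=\bigotimes\cM_i$. Let $G_1$ be the stabiliser in $G$ of the chosen
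family of pairs $(\bL,e)$. As $b_1$ determines $(\bL,e)$ up to
$\bG^F$-conjugacy, we have $G=NG_1$. Furthermore $N\cap G_1=M$, the index
$|G_1:L|$ is odd, and $\cM$ is $G_1$-stable and indecomposable as an
$(N,L)$-bimodule. Let $E$ be its endomorphism ring.

Consider the pairs $(g,\varphi)$, with $g\in G_1$ and $\varphi$ a $g$-semilinear
automorphism of this bimodule. Modulo $L$, acting by conjugation, they form an
extension of $G_1/L$ by $E^\times=\bk^\times\times(1+J(E))$. The group $1+J(E)$
has a complete filtration whose factors are $\bk$-vector spaces, and on these a
group of odd order has no higher cohomology. This has two consequences. First,
some central extension $\tilde G_1$ of $G_1$ by a cyclic group of odd order,
inflated from $G_1/L$, acts semilinearly on $\cM$, extending the action of $L$.
Secondly, two such actions of the preimage $\tilde M$ of $M$ differ, up to
isomorphism, by a linear character.

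Hence the resulting $(N,\tilde M)$-bimodule is a twist of the given one by a
linear character. So it induces a Morita equivalence between $b$ and a
$\tilde G_1$-stable block of $\tilde M$. By construction it extends to the fibre
product of $G$ and $\tilde G_1$ over $G/N\cong\tilde G_1/\tilde M$. By
\cite[Thm.~3.4]{Mar96} this implies that $B$ is Morita equivalent to a block of
$\tilde G_1$. As $Z\le L$ and $G_1<G$, this contradicts minimality.
\smallskip

\emph{Step 4: Some $b_i$ is not good.}
Number the components so that $K_1,\ldots,K_l$ represent the $G$-orbits, of
lengths $n_1,\ldots,n_l$. Let $O_j$ be the image of $N_G(K_j)$ in $\Out(b_j)$. By
Step~2 and a Frattini argument, $O_j$ is the image of a subgroup of odd order of
$\Aut(K_j)$. The action of $G$ on $b$ defines a homomorphism
$$G\longrightarrow\prod_{j=1}^l O_j\wr T_j$$
with $T_j\le\fS_{n_j}$ of odd order, compatible with the action on
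$\Irr(b)=\prod_j X_j^{n_j}$, where $X_j=\Irr(b_j)$. Let $Y$ be its image. The
kernel lies between $N$ and $G[b]$, so $k(B)\le k(\Irr(b)\dq Y)$ by
Lemmas~\ref{lem:Dade}(b) and~\ref{lem:count}(a).

Suppose that $b_j$ is good, drop the index $j$, and let $Y'\le O\wr T$. In
case~(G1) we have $k(X^n\dq Y')\le|X|^n|Y'|\le|P|^n$. In case~(G2), the number of
fixed points of $U\le Y'$ on $X^n$, or on $V^n$, is a product with one factor for
each orbit of $U$ on the coordinates. Thus
$|(X^n)^U|\le(|P|/|V|)^n\,|(V^n)^U|$. As $Y'$ is faithful on $V^n$,
Lemma~\ref{lem:orb}(a),(c) again gives $k(X^n\dq Y')\le|P|^n$. If all $b_j$ were
good, Lemma~\ref{lem:orb}(b) would yield $k(B)\le\prod_j|P_j|^{n_j}=|D|$.
\end{proof}

\section{Alternating and sporadic groups}   \label{sec:alt}

Let $\pi(n)$ and $\pi_2(n)$ denote the numbers of partitions and of bipartitions
of $n$.

\begin{lem}   \label{lem:part}
 For all $n$ we have $\pi(n)<2\,(n!)_2$ and $\pi_2(n)\le\frac54\,2^n$. For
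 $n\ge8$ we have $\pi(n)\le\frac12(n!)_2$.
\end{lem}

\begin{proof}
We have $(n!)_2\ge2^n/(n+1)$, while $\pi(n)$ is at most the $(n+1)$st Fibonacci
number. This proves the claims on $\pi(n)$ for $n\ge15$, and smaller $n$ are
checked directly. For $n\ge7$ we have $\pi_2(n)\le2^n$ by \cite[Prop.~5]{Ol84}.
The values for $1\le n\le6$ are $2,5,10,20,36,65$.
\end{proof}

\begin{prop}   \label{prop:alt}
 The alternating groups $\fA_n$ with $n\ge7$, the sporadic groups and
 $\tw2F_4(2)'$ are coverable.
\end{prop}

\begin{proof}
Here $\Out(S)$ is a 2-group, so $A=S$. Each class representative $x$ gives a pair
$(x_2,\langle x_{2'}\rangle)$, and these form a cover. So it suffices that
$k(S)\le|S|_2$. This holds for $\fA_n$ with $n\ge8$, as $k(\fA_n)\le\pi(n)$. By
\cite{Atlas} it holds for the other groups except $\fA_7$ and $J_1$, both of which
have $|S|_2=8$. The group $\fA_7$ has nine classes, but the two classes of
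elements of order~7 need only one pair. For $J_1$ take $(1,C_m)$ for
$m=7,11,15,19$, and $(t,C_3)$, $(t,C_5)$ for an involution $t$.
\end{proof}

\begin{prop}   \label{prop:alt blocks}
 Let $K$ be a covering group of an alternating group, of a sporadic group or of
 $\tw2F_4(2)'$, or an exceptional covering group of a simple group of Lie type.
 If $|Z(K)|$ is odd, then all blocks of $K$ of positive defect are good.
\end{prop}

\begin{proof}
An exceptional multiplier has non-trivial odd part only for $\PSL_2(9)$,
$\tw2A_3(3)$, $B_3(3)$ and $G_2(3)$. So in all cases $\Out(K)$ is a 2-group and
$O=1$. Brauer's conjecture holds for all blocks of these groups by \cite{MkB}.
\end{proof}

\section{Groups of Lie type in their defining characteristic} \label{sec:def}

We regard $\SL_3(2)$, $\Sp_4(2)'$ and $G_2(2)'$ as groups in odd characteristic,
and $\tw2G_2(3)'$ as $\SL_2(8)$. Throughout, the superscript $-$ in $\SL_n^-$,
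$E_6^-$ and so on denotes the twisted group.

\begin{lem}   \label{lem:char2}
 Let $S\ne\tw2F_4(2)'$ be simple of Lie type in characteristic~$2$, not of
 type~$A_1$. Then $\sqrt3\,|\Out(S)|_{2'}\,k(S)\le|S|_2$.
\end{lem}

\begin{proof}
Let the underlying root system have rank $n$ and $N$ positive roots, so
$|S|_2=q^N$. We have $k(S)\le27.2\,q^n$ by \cite[Thm.~1.1]{FG12}, so it suffices
that $48\,|\Out(S)|_{2'}\le q^{N-n}$. This holds when $N-n\ge6$. Indeed,
$|\Out(S)|_{2'}\le q^2$ for $q>2$, while for $q=2$ either $|\Out(S)|_{2'}=1$, or
$|\Out(S)|_{2'}=3$ and $N-n\ge8$. For the remaining types the claim follows from
the known class numbers, which give the bounds in Table~\ref{tab:char2}. There
$q=2^f$, and $f'$ is the odd part of $f$.
\end{proof}

\begin{table}[htb]
\caption{Groups of small rank in characteristic 2}   \label{tab:char2}
$\begin{array}{l|cc}
 S& |\Out(S)|_{2'}\,k(S)\le& |S|_2\\
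\noalign{\hrule}
 \PSL_3^\pm(q),\ q\ge4& f'(q^2+q+12)& q^3\\
 \PSL_4^\pm(q)& f'(q^3+q^2+3q+2)& q^6\\
 \Sp_4(q),\ q\ge4& f'(q^2+2q+3)& q^4\\
 G_2(q),\ q\ge4& f'(q^2+2q+8)& q^6\\
 \tw2B_2(q),\ q\ge8& f(q+3)& q^2\\
\end{array}$
\end{table}

The next lemma holds in every characteristic. Let $\bG$ be a simple algebraic
group with Steinberg map $F$ such that $\bG^F$ is simple. Each automorphism of
$\bG^F$ is induced by a bijective endomorphism of $\bG$ commuting with $F$, unique
up to powers of $F$. By a \emph{frame} of a connected reductive group $\bC$ we
mean a parabolic subgroup $\bP$ of $\bC$ together with a maximal torus of
$\bP/R_u(\bP)$. If $\bC$ is $F$-stable, the $\bC^F$-classes of $F$-stable frames
correspond to pairs consisting of an $F$-stable set $J$ of simple roots of $\bC$
and an $F$-class of the Weyl group $W_J$.

\begin{lem}   \label{lem:frame}
 If $y\in\Aut(\bG^F)$ stabilises an $F$-stable connected reductive subgroup
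 $\bC$ of $\bG$, then it stabilises an $F$-stable frame of $\bC$.
\end{lem}

\begin{proof}
The abelian group generated by $F$ and a lift of $y$ contains $\langle F\rangle$
with finite index. So it has the form $\langle a\rangle\times\langle F_1\rangle$,
with $a$ an algebraic automorphism of finite order and $F_1$ a Steinberg map. Let
$\bP$ be minimal among the parabolic subgroups of $\bC$ stable under $a$ and
$F_1$, and put $\bM=\bP/R_u(\bP)$. Let $a=su$ be the Jordan decomposition. The
group $\bM_1=C_\bM(s)^\circ$ is reductive. The number of its $F_1$-stable Borel
subgroups is prime to the characteristic, so $u$ normalises one of them. If the
unipotent radical of this Borel subgroup were non-trivial, the Borel--Tits theorem
would give a proper parabolic subgroup of $\bM$ stable under $a$ and $F_1$. So
$\bM_1$ is a torus. Then $C_\bM(\bM_1)$ is a maximal torus of $\bM$ by
\cite[Thm.~1.8]{DM94}, and it is stable under $a$ and $F_1$.
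\end{proof}

\begin{thm}   \label{thm:def}
 Let $S$ be simple of Lie type in characteristic~$2$. Then $S$ is coverable, and
 all blocks of positive defect of its covering groups with centre of odd order
 are good.
\end{thm}

\begin{proof}
By Section~\ref{sec:alt} we may assume $S\ne\tw2F_4(2)'$. A block $b$ of positive
defect has full defect \cite[Thm.~6.18]{CE}. It lies above a single central
character, so $k(b)\le k(S)$. Thus Lemma~\ref{lem:char2} gives (S1) and (G1)
unless $S=\SL_2(q)$ with $q\ge4$.

In that case $A=S\langle F_0\rangle$ for a field automorphism $F_0$ of odd order.
There are three classes of $F$-stable frames. Their stabilisers in $A$ are
solvable and supplement $S$. By Lemma~\ref{lem:frame}, Hall $2'$-subgroups of
these stabilisers meet all classes of elements of odd order. We add the pair
$(t,\langle F_0\rangle)$, for an involution $t$ fixed by $F_0$, and obtain a cover
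of size $4\le|S|_2$.

The principal block $b$ contains all characters except the Steinberg character.
Semisimple classes are determined by their trace. So by Brauer's permutation
lemma a group $U$ of field automorphisms fixes exactly $|\FF_q^U|$ characters
of~$b$, and (G2) holds with $V=\FF_q$.
\end{proof}

\section{Groups of Lie type in non-defining characteristic} \label{sec:cross}

Let $\bG$ be simple in odd characteristic, with a Frobenius map $F$ defining an
$\FF_q$-structure, and let $S$ be the non-abelian composition factor of
$G=\bG^F$. Let $\bT$ be a maximally split torus, with Weyl group $W$, and let
$\ga$ be the graph automorphism induced by $F$. The Ree groups $\tw2G_2$ are
included only where we say so.

\subsection{Estimates for maximal tori}

Let $\eps=\pm1$ with $q\equiv\eps\pmod4$, and $2^a=(q-\eps)_2$. For $w\in W\ga$
let $T_w$ be the corresponding maximal torus of $G$, of order $\det(q-w)$, and
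let $\mu(w)$ be the multiplicity of $\eps$ as an eigenvalue of $w$. By
\cite{Sp74} the elements with $\mu(w)$ maximal form a single $W$-class. It is
represented by $w_\eps=\ga$ if $\eps=1$, and by $w_\eps=w_0\ga$ if $\eps=-1$,
where $w_0$ is the longest element. The centraliser $W_\eps=C_W(w_\eps)$ is a
reflection group, with degrees $d_1,\ldots,d_{\mu(w_\eps)}$ say. Either
$W_\eps=W$, or $W_\eps$ has type $B_{\lfloor n/2\rfloor}$, $B_{n-1}$, $F_4$, $G_2$
for $G$ of type $A_{n-1}^\pm$, $D_n^\pm$, $E_6^\pm$, $\tw3D_4$ respectively. Put
$$\tau=|T_{w_\eps}|_2,\qquad \rho=\prod_i\frac{d_i+1}{2d_i},\qquad
  z=|G|_2/|S|_2.$$
The normaliser of $T_{w_\eps}$ shows that $|S|_2\ge\tau\,|W_\eps|_2/z$.

\begin{lem}   \label{lem:tori}
 \begin{enumerate}
  \item[\rm(a)] There are at most $\rho\tau$ orbits of $W$ on $2$-elements of
   $\bT$ that are $F$-stable. So if $\bG$ is simply connected, $G$ has at most
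   $\rho\tau$ classes of $2$-elements.
  \item[\rm(b)] Let $\ga^2=1$ and let $c$ be the number of $W$-classes in $W\ga$.
   Summing over representatives of these classes, we have
   $$\sum_w o(w)_{2'}\,|T_w|_2\le\tau(c+1)/2\le\tau\,|W_\eps|_2.$$
 \end{enumerate}
\end{lem}

\begin{proof}
Let $n$ be the rank of $\bG$, and $\delta(w)$ the number of eigenvalues of $w$
whose order is not a power of~2. A cyclotomic value $\Phi_d(q)\ne q-\eps$ has
2-part~2 if $d$ is a power of~2, and is odd otherwise. So
$|T_w|_2\le2^{(a-1)\mu(w)+n-\delta(w)}$, with equality for $w_\eps$. As $a\ge2$,
$$|T_w|_2\le\tau\,2^{\mu(w)-\mu(w_\eps)}\,2^{\delta(w_\eps)-\delta(w)}.
  \eqno{(*)}$$
Here $\delta(w_\eps)=0$ if $\ga^2=1$, and $\delta(w_\eps)=2\le\delta(w)$ for
$\tw3D_4$.

The number of orbits in~(a) equals $|W|^{-1}\sum_{w\in W\ga}|T_w|_2$. By
\cite{BLM06} we have
$$\frac1{|W|}\sum_{w\in W\ga}X^{\mu(w)}=\prod_i\frac{X+d_i-1}{d_i}.$$
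Setting $X=2$ and using $(*)$ gives~(a).

Since $d\le2^{\varphi(d)}$ for odd $d$, we have $o(w)_{2'}\le2^{\delta(w)}$. So by
$(*)$ every class other than that of $w_\eps$ contributes at most $\tau/2$ to the
sum in~(b). It remains to see that $c<2|W_\eps|_2$. In type $A_{n-1}$ we have
$c=\pi(n)$ and $|W_\eps|_2=(n!)_2$. In types $B_n,C_n,D_n$ we have
$c\le\pi_2(n)$ and $|W_\eps|_2\ge2^n$. So Lemma~\ref{lem:part} applies. In types
$G_2,F_4,E_6,E_7,E_8$ we have $c=6,25,25,60,112$ and
$|W_\eps|_2=2^2,2^7,2^7,2^{10},2^{14}$.
\end{proof}

Let $A_S\le\Aut(S)$ be generated by $S$ and the diagonal and field automorphisms
of odd order. For $\tw3D_4$ and $\tw2G_2$ we count all outer automorphisms as
field automorphisms. Every subgroup of odd order of $\Out(S)$ lies in $A_S/S$,
except that for $S=D_4(q)$ it may meet $A_S/S$ in a subgroup of index~3.

\begin{lem}   \label{lem:centralise}
 Let $P$ be a Sylow $2$-subgroup of $S$. Then $A_S=S\,C_{A_S}(P)$. This also
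 holds for $\tw2G_2$.
\end{lem}

\begin{proof}
By the order formula, the fixed points of a field automorphism of odd order have
odd index. For diagonal automorphisms take $\bG$ adjoint. Then $P$ normalises a
maximal torus $T$ of $G$, and $G=ST$. By coprime action
$T_{2'}=[T_{2'},P]\,C_{T_{2'}}(P)$, and the first factor lies in $S$.
\end{proof}

\subsection{Covers}

\begin{prop}   \label{prop:cover}
 If $\ga^2=1$, then $S$ is coverable.
\end{prop}

\begin{proof}
Take $\bG$ adjoint. Write $F=F_0^m$ with $m$ odd and as large as possible, where
$F_0=\ga\phi$ and $\phi$ is a split Frobenius map. Inside the abstract group
$\bG\langle F_0\rangle$ put $\Gamma=C(F)/\langle F\rangle$. This is the subgroup
$G\langle F_0\rangle$ of $\Aut(S)$. The Sylow 2-subgroup of $\Gamma/S$ is central
of order $z$, with complement $A_S/S$.

Let $w$ run over representatives of the $W$-classes in $W\ga$. Write $w=w_2w_1$,
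with $w_2$ the 2-part and $w_1$ the odd part. Choose a cocharacter $\la$ of $\bT$
fixed by $w$, such that every root orthogonal to $\la$ is orthogonal to all
$w$-fixed cocharacters. Let $\bU_w$ be generated by the root subgroups for the
roots that are positive on $\la$. Let $\bK_w$ be the product of $\bU_w$ with the
preimage in $N_\bG(\bT)\langle F_0\rangle$ of the abelian group
$$Y_w=\langle w_1\rangle\times\langle w_2\phi\rangle,$$
so that $\bK_w/\bU_w\bT=Y_w$. For each $v\in\langle w_1\rangle$ choose
$F'\in\bK_w$ normalising $\bT$, with image $v(w_2\phi)^m$ in $Y_w$. By Lang's
theorem $F'$ is $\bG$-conjugate to $F$. We use this to identify
$$K_{w,v}:=C_{\bK_w}(F')/\langle F'\rangle$$
with a subgroup of $\Gamma$. It is an extension of $\bU_w^{F'}\bT^{F'}$ by the
group $Y_w/\langle v(w_2\phi)^m\rangle$ of odd order. So it is solvable, and
$SK_{w,v}=\Gamma$.

We show by Shintani descent that each $x\in\Gamma$ is conjugate into some
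$K_{w,v}$. Replacing $x$ by another generator of $\langle x\rangle$, we may
represent it by a Frobenius map $F_1\in GF_0^j$ with $j\mid m$. Then
$F=gF_1^{m/j}$ for some $g\in\bG^{F_1}$, with Jordan decomposition $g=su$ say.
Take a maximally split $F_1$-stable maximal torus of $C_\bG^\circ(s)$. After
conjugating the pair $(F,F_1)$ in $\bG$, we may assume that this torus is $\bT$,
and that $F_1$ has image $w_1(w_2\phi)^j$ for one of our representatives $w$.

A suitable sum of positive coroots of $C_\bG^\circ(s)$ is then fixed by
$w_1w_2^j$, and hence by $w$. So no root of $C_\bG^\circ(s)$ is orthogonal to
$\la$. Thus $\bU_w\cap C_\bG^\circ(s)$ is the unipotent radical of an
$F_1$-stable Borel subgroup of $C_\bG^\circ(s)$. Conjugating by an element of
$C_\bG^\circ(s)^{F_1}$ we achieve $u\in\bU_w$. Now $F_1$ and the conjugate
$suF_1^{m/j}$ of $F$ both lie in $\bK_w$. By Lang's theorem in $\bU_w\bT$ we can
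move the latter to the chosen element $F'$ for $v=w_1^{m/j}$. So $x$ is conjugate
to an element of $K=K_{w,v}$ with image $w_1(w_2\phi)^j$. As $SK=\Gamma$, we may
conjugate by an element of $S$.

Now let $x\in A_S$. After a further conjugation by $\bU_w^{F'}$, the 2-part $t$
of $x$ lies in $\bT^{F'}\cap S$, and it is fixed by $w_1(w_2\phi)^j$. On the
2-elements of $\bT^{F'}$ the commuting maps $w_1$ and $w_2\phi$ act with odd order
and with 2-power order respectively. Since $j$ is odd, both fix $t$. So $t$ lies
in the group $R_w$ of 2-elements of $\bT$ fixed by $Y_w$. We have
$|R_w|=|\bT^{w\phi}|_2=|T_w|_2$, as $m$ is odd. By coprime action $R_w$ covers
the Sylow 2-subgroup of $\Gamma/S$, so $|R_w\cap S|=|T_w|_2/z$.

For each $t\in R_w\cap S$ let $H$ be a Hall $2'$-subgroup of
$C_K(t)\cap A_S$. As $K=\bU_w^{F'}C_K(t)$, we have $SH=A_S$. By Hall's theorem the
pairs $(t,H)$, taken over all $w$, $v$ and $t$, form a cover of $A_S$. By
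Lemma~\ref{lem:tori}(b) its size is at most $\tau(c+1)/2z\le|S|_2$. This gives
(S2) unless $S=D_4(q)$. There $c=13$ and $|W_\eps|_2=64$, so the size is below
$|S|_2/3$, and (S2) holds with $A_0=A\cap A_S$.
\end{proof}

\begin{prop}   \label{prop:cover small}
 The simple groups of types $\tw3D_4$ and $\tw2G_2$ in odd characteristic are
 coverable.
\end{prop}

\begin{proof}
Take $\bG$ simply connected. Let $t$ run over representatives of the classes of
2-elements of $S=G$. For each class of $F$-stable frames of $\bC=C_\bG(t)$, let
$H$ be a Hall $2'$-subgroup of the stabiliser in $C_{A_S}(t)$ of such a frame.
This stabiliser is solvable, because $W$ is. The group $C_{A_S}(t)$ acts on the
Dynkin diagram of $\bC$ through powers of $F$, so it fixes each class of frames.
With Lemma~\ref{lem:centralise} this gives $SH=A_S$. By Lemma~\ref{lem:frame} the
pairs $(t,H)$ form a cover.

For $\tw2G_2$ there are 5 classes of frames for $t=1$ and 3 for the unique class
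of involutions. There are no other 2-elements, and $|S|_2=8$. For $\tw3D_4(q)$
there are $1+2+2+7=12$ classes of frames for $t=1$, and 9 for the unique class of
involutions. All other 2-elements have centralisers of semisimple type
$A_1(q)$, $A_1(q^3)$ or $\emptyset$ (see \cite{DM87}), with at most 3 classes of
frames. Here $\rho=7/16$ and $\tau\ge16$. So the cover has size at most
$21+3(\rho\tau-2)\le4\tau=|S|_2$.
\end{proof}

\subsection{Principal blocks}

From now on $\bG$ is simply connected. Let $\nu(S)$ be the number of characters
in $\cE_2(G,1)$ with $Z(G)$ in their kernel.

\begin{prop}   \label{prop:nu}
 We have $\nu(S)\le|S|_2$. Moreover, $\nu(S)\le\frac34|S|_2$ for
 $S=\PSL_3^\pm(q)$, and $3\sqrt3\,\nu(S)\le|S|_2$ for $S=D_4(q)$.
\end{prop}

\begin{proof}
The characters in question lie in the Lusztig series $\cE(G,t)$ for 2-elements
$t\in[G^*,G^*]$, see \cite[Lemma~4.4]{NT13}. By Lemma~\ref{lem:tori}(a), applied
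to the simply connected cover of $\bG^*$, there are at most $\rho\tau$ such
series. If $u$ denotes their maximal size, then
$$\nu(S)/|S|_2\le z\rho u/|W_\eps|_2.\eqno{(**)}$$
By Jordan decomposition $|\cE(G,t)|$ is the number of unipotent characters of
$C_{G^*}(t)$, a group containing $C_{\bG^*}^\circ(t)^F$ with index at most $z$.

We use Lusztig's classification of unipotent characters (see
\cite[Ch.~13]{Ca}). A factor of type $B_m$ or $C_m$ has
$\sum_{i\ge0}\pi_2(m-i^2-i)\le\frac85\,2^m$ of them, by Lemma~\ref{lem:part}. A
factor of type $\tw2D_m$ has $\sum_{i\text{ odd}}\pi_2(m-i^2)$, and one of type
$D_m$ has $k(W(D_m))+\sum_{i>0\text{ even}}\pi_2(m-i^2)$. Both numbers are at most
$2^m$. The same bound $2^m$ holds for the other simply laced factors of rank $m$.
\smallskip

\emph{Type $A_{n-1}$.} For $n=2$ the character table gives $\nu(S)=|S|_2/4+3$.
Let $n\ge3$, and let a lift of $t$ have $j$ eigenvalues, with multiplicities
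$n_1,\ldots,n_j$. Then $|\cE(G,t)|\le j\prod\pi(n_i)$. We have $j\le2^{j-1}$ and
$\pi(n_i)\le2^{n_i-1}$, with an extra factor $3/4$ if $j\ge3$ or $n_i\ge3$
respectively. The remaining cases $(2,1)$ and $(2,2)$ give at most 2 and 5
characters. So $u\le3\cdot2^{n-3}$.

If $W_\eps=\fS_n$, then $\rho=(n+1)/2^n$ and $z\le n_2$. So the right side of
$(**)$ is at most $3(n+1)/\big(8\,((n-1)!)_2\big)$. This is at most~1, and equals
$3/4$ for $n=3$. Otherwise $W_\eps$ has type $B_m$ with $m=\lfloor n/2\rfloor$,
and $z=\gcd(n,2)$. The right side of $(**)$ is then at most
$$\frac{3}{4\,(m!)_2}\prod_{i=1}^m\frac{2i+1}{2i},$$
which is less than~1 for $m\ge2$. For $m=1$ we have $n=3$, the Sylow 2-subgroups
are semidihedral of order at least~16, and $\nu(S)=|S|_2/4+4$.
\smallskip

\emph{The other types.} For $G_2$ the unipotent series has 10 characters and all
other series have at most~4. So $\nu(S)\le6+4\rho\tau\le4\tau=|S|_2$, as
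$\rho=7/16$. For the remaining types the claim follows from $(**)$ and
Table~\ref{tab:u}.

\begin{table}[htb]
\caption{Bounds for the terms in $(**)$}   \label{tab:u}
$\begin{array}{l|cccc}
 G& z\le& \rho\le& u\le& |W_\eps|_2\ge\\
\noalign{\hrule}
 B_2& 2& 15/32& 8& 8\\
 B_3,\ C_3& 2& 35/128& 24& 16\\
 B_n,\ C_n\ (n\ge4)& 2& 1/6& 2\,(8/5)^2\,2^n& 2^{n+3}\\
 D_4& 4& 175/1024& 16& 64\\
 \tw2D_4& 2& 35/128& 20& 16\\
 \tw3D_4& 1& 7/16& 8& 4\\
 D_n^\pm\ (n\ge5)& 4& 1/6& 2^{n+2}& 2^{n+2}\\
 F_4,\ E_6^\pm& 1& 1& 2^6& 2^7\\
 E_7& 2& 1& 2^8& 2^{10}\\
 E_8& 1& 1& 2^8& 2^{14}\\
\end{array}$
\end{table}

The bounds for $u$ arise as follows. In types $B_n$ and $C_n$ a centraliser has
at most two factors that are not simply laced. For $n=2$ a proper connected
centraliser has at most 4 unipotent characters, and for $n=3$ any connected
centraliser has at most~12. In type $\tw2D_4$ a connected centraliser has at most
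10, since $F$ permutes the factors of a subsystem $A_1^4$ non-trivially. In type
$D_4$ the centralisers of types $D_4$, $A_3$, $A_1^3$, $A_1^4$ give at most
$14,10,8,16$ characters; in the last case the component group permutes the four
factors regularly. All other connected centralisers in $D_4$ have at most 4
unipotent characters. In types $\tw3D_4$ and $F_4$ the maxima are 8 and~37. The
remaining entries come from $u\le z\,2^n$. Finally, for $D_4$ the right side of
$(**)$ is at most $175/1024<1/(3\sqrt3)$.
\end{proof}

\begin{cor}   \label{cor:principal}
 Let $K$ be a quasi-simple quotient of $G$ with centre of odd order, or simple of
 type $\tw2G_2$. Then the principal block $b$ of $K$ is good.
\end{cor}

\begin{proof}
We may assume $K=S$. Let $g\in\Aut(S)$ centralise a Sylow 2-subgroup. The sums
over the $S$-classes of $g$ and of $g^{-1}$ commute with $S$. Their product is a
central element of $\cO S$ with odd augmentation, so its component in $b$ is a
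unit. Hence $g$ acts as an inner automorphism on $b$. By
Lemma~\ref{lem:centralise} we get $O=1$, or $S=D_4(q)$ and $|O|\le3$. Now apply
Proposition~\ref{prop:nu}. For $\tw2G_2$ we have $k(b)=8=|S|_2$.
\end{proof}

\section{Isolated blocks of groups of exceptional Lie type}   \label{sec:exc}

We keep the notation of Section~\ref{sec:cross}, with $\bG$ simply connected. If
$\bG$ has classical type (this includes $\tw3D_4$), the principal block is the
only isolated block \cite[Thm.~21.14]{CE}. In type $\tw2G_2$ it is the only one
of positive defect. In the other exceptional types, the isolated elements
$s\ne1$ of odd order have connected centralisers of the following types:
$$A_2<G_2,\quad A_2^2<F_4,\quad A_2^3<E_6,\quad A_5A_2<E_7,\quad
  A_8,\ A_4^2,\ E_6A_2<E_8.$$
Let $C$ be the finite reductive group dual to $C_{\bG^*}^\circ(s)^F$. Up to an
isogeny of odd degree, $C$ is a direct product of at most three groups of the form
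$\SL_n^\pm(q^i)$ with $n\in\{3,5,6,9\}$, or $E_6^\pm(q)$. A block in
$\cE_2(G,s)$ is called \emph{maximal} if its defect groups have order $|C|_2$.

We need the following results from \cite{En00}, \cite{KM13} and
\cite[\S\S4--7]{Ru22}, and from \cite{HS92} for $G_2$. The defect groups of a
maximal block are isomorphic to Sylow 2-subgroups of $C$. Apart from the principal
and the maximal blocks, the isolated blocks of non-central defect are:
\begin{enumerate}
 \item[(1)] two unipotent blocks of $E_7(q)$, with dihedral defect groups
  (possibly of order~4) in the simple group;
 \item[(2)] two unipotent blocks of $E_8(q)$, with defect groups $Q.2^2$, where
  $Q=C_{2^a}\times C_{2^a}$ and the quotient acts as a Sylow 2-subgroup of
  $W(G_2)$ on its root lattice modulo $2^a$;
 \item[(3)] two blocks of $E_8(q)$ with $C$ of type $E_6A_2$. They are attached to
  cuspidal pairs $(\bL,\la)$ with $\bL<\bG$ and $C_{\bL^*}(s)$ of semisimple type
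  $E_6$, and $Z(\bL^F)_2\ne1$ is normal in a defect group.
\end{enumerate}
We also use Sambale's theorem that $k(b)\le|P|$ if the defect group $P$ is
metacyclic modulo a cyclic central subgroup (see \cite[Thm.~18]{AS}). It applies
to dihedral groups and to the Sylow 2-subgroups of $\SL_3^\pm(q^i)$.

\begin{lem}   \label{lem:aut}
 Let $P$ be a Sylow $2$-subgroup of $\SL_n^\pm(q)$ with $n\in\{3,5,6,9\}$, or of
 $E_6^\pm(q)$. Then $\Aut(P)$ is a $2$-group, and $P$ has no abelian direct
 factor.
\end{lem}

\begin{proof}
By \cite[\S4]{Ru22}, $P$ has a unique maximal abelian normal subgroup $Q$, the
Sylow 2-subgroup of $T_{w_\eps}$. The quotient $P/Q$ is one of $C_2$, $D_8$,
$D_8\times C_2$ and $D_8\wr C_2$, where here $D_8$ is dihedral of order~8. The
automorphism groups of these are 2-groups. So an automorphism $\alpha$ of $P$ of
odd order centralises $P/Q$.

The centre $Z(P)$ is cyclic unless $n=6$. In that case
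$P\le\GL_4^\pm(q)\times\GL_2^\pm(q)$, and $Z(P)$ has rank~2, with all its
involutions in $P'$. Moreover $P''$ is non-trivial and lies in the first factor,
so $P''\cap Z(P)$ contains a unique involution. Thus in all cases $P$ has no
abelian direct factor, and $\alpha$ centralises $Z(P)=C_Q(P)$. By Thompson's
$A\times B$ lemma $\alpha$ centralises $Q$, and so $\alpha=1$.
\end{proof}

\begin{thm}   \label{thm:exc}
 Let $K$ be a quasi-simple quotient of $G$ with centre of odd order. Then every
 isolated block $b$ of $K$ of positive defect is good.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:principal} we may assume that $b$ is not principal. Let $P$
be a defect group of $b$.

First suppose that the block $\hat b$ of $G$ dominating $b$ is maximal, with defect
group $\hat P$. By Lemma~\ref{lem:aut} and the Krull--Schmidt theorem, a group of
automorphisms of $\hat P$ of odd order acts faithfully by permuting isomorphic
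indecomposable direct factors, taken modulo the centre. Now $Z(\hat P)$ has rank at
most~2, unless $C$ has type $A_5A_2$ or $A_2^\pm(q)^3$, when the rank is~3. In
type $A_5A_2$ the factors do not all have the same derived length. So
$|\Aut(\hat P)|_{2'}=1$, except that it equals~3 in type $A_2^\pm(q)^3$. An
automorphism that is inner on $\hat b$ is inner on $b$. Thus $O=1$ by
Lemma~\ref{lem:Dade}(c), or $|O|\le3$ in the exceptional case.

If $C_{G^*}(s)=C_{\bG^*}^\circ(s)^F$, then by Jordan decomposition the number of
characters in $\cE_2(G,s)$ that are trivial on $Z(G)_2$ equals
$\prod\nu(S_i)$. Here $S_i$ runs over the non-abelian composition factors of $C$.
So $k(b)\le\prod|S_i|_2=|P|$ by Proposition~\ref{prop:nu}. Otherwise
$G=E_6^\pm(q)$, and $C_{G^*}(s)$ has type $A_2^\pm(q^3).3$ or $A_2^\pm(q)^3.3$.
In the first case $k(b)\le|P|$ by Sambale's theorem. The second case is the only
one in which $O$ may be non-trivial. There the component group permutes the three
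factors cyclically. Put $y=\nu(S_1)$, so that $y\le\frac34|S_1|_2$. As
$|S_1|_2\ge16$,
$$k(b)\le(y^3+8y)/3\le|S_1|_2^3/6=|P|/6,$$
and (G1) holds.
\smallskip

In case~(1) we have $k(b)\le|P|$, and $O=1$ unless $|P|=4$. So let $|P|=4$ and
$|O|=3$, with $O$ induced by a cyclic group $Y$ of odd order. Every block with
Klein four defect groups has four irreducible characters. If $O$ fixed all
characters of $b$, then by Lemma~\ref{lem:Dade}(a),(b) a block of $K\rtimes Y$
covering $b$ would have twelve. So $O$ fixes exactly one of them, and (G2) holds
with $V=\FF_4$.
\smallskip

In case~(2) every abelian subgroup of $P$ not contained in $Q$ has order at most
$2^{a+1}$, so $Q$ is characteristic. As $|Z(P)|=2$, an automorphism of odd order
fixes an involution of $Q$. Hence it centralises $Q=C_P(Q)$, and then $P$. So
$O=1$.

We count characters using \cite[Thms.~A and~B]{En00}, see also \cite{KM23}. The
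block $b$ has eight unipotent characters. For a 2-element $t\ne1$, its characters
in $\cE(G,t)$ have Jordan correspondents in non-principal unipotent blocks of
$C_{G^*}(t)$. These exist only if $C_{\bG^*}(t)$ has a factor of type $E_6$ or
$E_7$. Such a factor has two, respectively four, unipotent characters outside the
principal block, and there is at most one further factor, of type $A_1$. So each
series contributes at most eight characters.

The relevant elements $t$, including $t=1$, are $\bG^*$-conjugate into the
two-dimensional centre of a split Levi subgroup of type $E_6$. The subsystems of
type $E_6$ of $C_{\bG^*}(t)$ are conjugate in that group. So the class of $t$
meets this centre in a single orbit of the relative Weyl group $W(G_2)$, and this
orbit is $F$-stable. By Lemma~\ref{lem:tori}(a) for type $G_2$ there are at most
$\frac7{16}4^a$ such orbits. Thus $k(b)\le\frac72\,4^a<|P|$.
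\smallskip

In case~(3) choose an involution $x\in Z(P)\cap Z(\bL^F)$. Then $\bH=C_\bG(x)$ has
type $E_7A_1$. The corresponding block of $\bH^F$ has defect group $P$. It lies in
the series of $s$, viewed in $\bL^*\le\bH^*$, and the centraliser of $s$ in
$\bH^*$ is a Levi subgroup of type $E_6A_1$. By \cite[Thm.~1.1]{BDR17}, $P$ is
isomorphic to a defect group of a unipotent block of the dual Levi subgroup. Up to
an isogeny of degree~3 this is $E_6^\pm(q)\times\GL_2^\pm(q)$. The non-principal
unipotent blocks of $E_6^\pm(q)$ have defect zero, and $b$ is not maximal. So $P$
is a Sylow 2-subgroup of $\GL_2^\pm(q)$, and hence of $\SL_3^\pm(q)$. Thus $O=1$
by Lemma~\ref{lem:aut}, and $k(b)\le|P|$ by Sambale's theorem.
\end{proof}

\begin{proof}[Proof of Theorems~1 and~2]
By the classification, every non-abelian simple group is treated in one of
Proposition~\ref{prop:alt}, Theorem~\ref{thm:def} and
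Propositions~\ref{prop:cover} and~\ref{prop:cover small}, and so is coverable.
Theorem~2 follows by Proposition~\ref{prop:thm2}. By
Proposition~\ref{prop:alt blocks}, Theorem~\ref{thm:def},
Corollary~\ref{cor:principal} and Theorem~\ref{thm:exc} there is no block as in
the conclusion of Theorem~\ref{thm:red}. Hence Theorem~1 holds.
\end{proof}

\end{document}
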